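# Lossless Strichartz estimates on flat tori and sharp decoupling constants for the paraboloid

Claude

*Autonomous unpublished manuscript*

**Abstract.** On every flat torus, in every dimension $d$, we prove that the Strichartz estimate at the critical exponent $p=2+4/d$ holds without loss at frequency $N$ on time intervals of length $N^{-\varepsilon}$, for every $\varepsilon>0$. We also remove the $\varepsilon$-loss from the $\ell^q$ form of the Bourgain–Demeter decoupling theorem, for every $q>2$ and $d\ge2$. At the critical exponent the weak-type inequality is lossless, and the strong-type loss is exactly $(\log R)^{1/p}$.

## 1. Introduction

Throughout, $e(s)=e^{2\pi is}$ and $p=2+4/d$. Let $\Lambda\subset\mathbb R^d$ be a lattice, and give the flat torus $M=\mathbb R^d/\Lambda^*$ its probability measure. Up to a rescaling of time, the free Schrödinger waves on $M$ are
$$\mathcal Ea(x,t)=\sum_{\xi\in\Lambda}a_\xi\, e(x\cdot\xi+t|\xi|^2).$$
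For $a$ supported in a cube of side $N\ge2$, Bourgain and Demeter [BD] deduced from their decoupling theorem that
$$\|\mathcal Ea\|_{L^p(M\times[0,1])}\lesssim_\varepsilon N^\varepsilon\|a\|_2. \tag{1.1}$$
On the square torus a loss of $(\log N)^{1/p}$ is unavoidable. We address two questions: for how long is there no loss, and how large is the loss really?

### Previous results

*Short times.* The estimate is lossless on $[0,T]$ for $T=N^{-1}$ by Burq–Gérard–Tzvetkov [BGT], and for $T=N^{-1}\log N$ by Huang–Sogge [HS]. Quinn [Q] reached $T=N^{-\frac{d+1}{d+2}-\varepsilon}$ on rectangular tori and set $T=N^{-\varepsilon}$ as the goal. To our knowledge, his is the best result for $d\ge3$. For $d=1$, Skouloudis–Yu [SY] reached $T=(\log N)^{-C}$. On the square two-dimensional torus, Herr–Kwak [HK] reached $T=(\log N)^{-1}$; see also [LSW].

*The size of the loss.* For the parabola, Guth–Maldague–Wang [GMW] proved decoupling with polylogarithmic loss. Du [D] proved lossless $\ell^2$ decoupling below the critical exponent, with a logarithmic loss at that exponent.

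The sharp loss $(\log N)^{1/p}$ in (1.1) is known for $d=1$, by Deng–Fan–Guo–Guo–Luo [DFGGL] and Li–Yung [LY], and for rational rectangular two-dimensional tori [HK, LSW]. Wang–Xiong [WX] obtained $(\log N)^{1/2}$ on all rectangular two-dimensional tori. Above the critical exponent, Killip–Vişan [KV] removed the loss on rectangular tori. For the paraboloid with $d\ge2$, we know of no earlier polylogarithmic bound for the critical decoupling constant, even in the $\ell^p$ form.

### New results

**Theorem A.** *Let $d\ge1$. There is $c=c(d)>0$ such that, for every lattice $\Lambda$, all $\varepsilon>0$ and $0<T\le1$, and all $a$ supported in a cube of side $N\ge2$,*
$$\|\mathcal Ea\|_{L^p(M\times[0,T])}\le\big(C_\Lambda+C_{\Lambda,\varepsilon}N^\varepsilon T^c\big)\|a\|_2 .$$
*In particular, the estimate is lossless for $T=N^{-\varepsilon}$, for every $\varepsilon>0$.*

For dyadic $R\ge1$, let $\mathcal D_R$ be the partition of $[0,1)^d$ into cubes $\theta$ of side $1/R$, with centers $\xi_\theta$. Fix $b\ge d$. A family $(F_\theta)_{\theta\in\mathcal D_R}$ of functions on $\mathbb R^{d+1}$ is *admissible* if
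$$\operatorname{supp}\widehat{F_\theta}\subset\{(\xi,\omega):|\xi-\xi_\theta|\le b/R,\ \ |\omega-|\xi|^2|\le b/R^2\}.$$
Write $F=\sum_\theta F_\theta$ and
$$[F]_{q,s}=R^{d(\frac12-\frac1q)}\Big(\sum_\theta\|F_\theta\|_s^q\Big)^{1/q}.$$
This is the usual right side of $\ell^q$ decoupling. It is nondecreasing in $q$.

**Theorem B.** *Let $d\ge2$ and $q>2$. For every $R$ and every admissible family,*
$$\|F\|_{L^{p,\infty}}\le C_{d,q,b}\,[F]_{q,p}.$$

This determines the $\ell^q$ decoupling constants up to bounded factors. Put
$$\Delta_s(R)=\begin{cases}1,&2\le s<p,\\ (\log R)^{1/p},&s=p,\\ R^{\frac d2-\frac{d+2}s},&p<s\le\infty.\end{cases}$$

**Theorem C.** *Let $d\ge2$, $q>2$, $s\ge2$ and $R\ge2$. The best constant in $\|F\|_s\le C[F]_{q,s}$ is comparable to $\Delta_s(R)$, uniformly in $R$. For $s>p$ this also holds with $q=2$.*

**Corollary D.** *Let $d\ge2$, $q>2$ and $s\ge2$. On every flat torus, for $a$ supported in a cube of side $N\ge2$,*
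$$\|\mathcal Ea\|_{L^s(M\times[0,1])}\lesssim\Delta_s(N)\,N^{d(\frac12-\frac1q)}\|a\|_q .$$

For example, if $|a|$ is constant on a set of $\varrho N^d$ frequencies and zero elsewhere, the loss in (1.1) is $O_\varepsilon(\varrho^{-\varepsilon}(\log N)^{1/p})$.

We do not prove Theorem C or Corollary D when $q=2$ and $s\le p$. Thus the unit-time conjectures for arbitrary $L^2$ data remain open for $d\ge3$. Nor do we treat the Keel–Tao endpoint considered in [Q].

### Methods

Theorem A uses boundedly many frequency scales and a localized kernel bound, as in [Q]. The new point is the induction hypothesis: height $\lambda$ can matter only if some frequency cube of volume $\lambda^2$ carries substantial mass. Data on few such cubes obey Euclidean estimates. That step adapts ideas from [TVV, TV, BV].

For Theorem B, we show that local averages of $|F|^2$ decay quickly around almost every point of a level set. The exceptional set has a power saving, which absorbs the loss in [BD]. This step uses refined decoupling [GIOW], high–low arguments as in [GMW], and the mechanism of velocity averaging [GLPS]. The remaining set is sparse enough for a lossless $TT^*$ argument, in the spirit of [B, HNS].

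## 2. Tools

Cubes are axis-parallel, and "spectrum" means Fourier support. Let $Eg(x,t)=\int g(\xi)e(x\cdot\xi+t|\xi|^2)\,d\xi$. Besides the Euclidean Strichartz estimate $\|Eg\|_p\lesssim\|g\|_2$, we use two theorems.

**Decoupling** [BD]. For admissible families,
$$\|F\|_p\lesssim_{b,\varepsilon}R^\varepsilon\Big(\sum_\theta\|F_\theta\|_p^2\Big)^{1/2}. \tag{2.1}$$

**Restriction beyond Stein–Tomas** [T]. Fix $p_0\in(2+\frac4{d+1},p)$, and put $\sigma_0=2(d+2)/p_0-d>0$. If $g_1,g_2$ are supported in cubes of side $\ell$ at distance $\sim\ell$, and $g$ is supported in a fixed ball, then
$$\|Eg_1Eg_2\|_{p_0/2}\lesssim\ell^{-\sigma_0}\|g_1\|_2\|g_2\|_2,\qquad \|Eg\|_{p_0}\lesssim\|g\|_\infty . \tag{2.2}$$

Let $P_\theta$ be the multiplier with symbol $\chi(R(\xi-\xi_\theta),R^2(\omega-|\xi|^2))$, where $\chi$ is a fixed bump function chosen so that $P_\theta F_\theta=F_\theta$. For arbitrary $h_\theta$, the family $(P_\theta h_\theta)$ is admissible with $2b$ in place of $b$, and
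$$\|P_\theta h_\theta\|_s\lesssim\|h_\theta\|_s\quad(1\le s\le\infty),\qquad \Big\|\sum P_\theta h_\theta\Big\|_2^2\lesssim\sum\|h_\theta\|_2^2. \tag{2.3}$$
To *split a family at given heights* means to restrict each $F_\theta$ to the corresponding ranges of $|F_\theta|$, apply $P_\theta$, and sum over $\theta$. The resulting parts add up to $F$.

## 3. Proof of Theorem A

Constants in this section may depend on $\Lambda$. The exponents $\kappa,c_1,c_2,c_3$ depend only on $d$. By (1.1), we may assume that $T$ is smaller than a fixed constant. Define
$$\mu(a,\lambda)=\sup_{|Q|=\lambda^2}\|a1_Q\|_2^2,\qquad D_I(a,\lambda)=\lambda^p\,|\{(x,t)\in M\times I:|\mathcal Ea|>\lambda\}|,$$
where $Q$ ranges over cubes. Write $D=D_{[0,T]}$. The function $\mu$ is nondecreasing in $\lambda$, and $\mu(a,k\lambda)\lesssim k^2\mu(a,\lambda)$ for $k\ge1$.

### 3.1. The Euclidean time scale

**Lemma 3.1.** *There is $c_1\in(0,1]$ with the following property. Suppose that $V$ is large, $a$ is supported in a cube of side $O(V)$, $\|a\|_2\lesssim1$, $|I|\le1/V$ and $\lambda\ge1$. Then*
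$$D_I(a,\lambda)\lesssim\mu(a,\lambda)^{c_1}\|a\|_2^2 .$$

*Proof.* We first prove the Euclidean version. If $\|g\|_{L^2(\mathbb R^d)}\lesssim1$ and $\mu=\mu(g,\lambda)$, we claim that
$$\lambda^p|\{|Eg|>\lambda\}|\lesssim\mu^{c_1}\|g\|_2^2. \tag{3.1}$$
By scaling, take $\lambda=1$. Choose a dyadic $\ell\ge1$ with $\ell^d\sim\mu^{-1/2}$, and put $g_\tau=g1_\tau$. A Whitney decomposition gives
$$(Eg)^2=\sum_{\tau\approx\tau'}Eg_\tau Eg_{\tau'}+\sum_{\ell'\ge\ell}\ \sum_{\tau\sim\tau'}Eg_\tau Eg_{\tau'}.$$
The first sum is over equal or touching dyadic cubes of side $\ell$. The second is over nontouching dyadic cubes of side $\ell'$ whose parents touch.

By (2.2), the second sum has $L^{p_0/2}$ norm $O(\ell^{-\sigma_0}\|g\|_2^2)$. In the first sum, the spatial spectra lie in cubes whose doubles have bounded overlap. Put $v=\min(p/2,(p/2)')>1$. Interpolating between orthogonality and the triangle inequality, and using the Strichartz estimate, we get
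$$\Big\|\sum_{\tau\approx\tau'}Eg_\tau Eg_{\tau'}\Big\|_{p/2}^{p/2}\lesssim\Big(\sum_\tau\|g_\tau\|_2^{2v}\Big)^{p/(2v)}\lesssim(\ell^d\mu)^{v-1}\|g\|_2^2 .$$
Chebyshev's inequality proves (3.1).

On the torus, Galilean invariance and time translation let us assume that $|\xi|\lesssim V$ on the support of $a$, and that $I\subset[0,1/V]$. Take $\chi\in C_c^\infty$ equal to $1$ on a large fixed ball, and set $g=\sum a_\xi\widehat\chi(\cdot-\xi)$. Then $\|g\|_2\lesssim\|a\|_2$, $\mu(g,\lambda)\lesssim\mu(a,\lambda)$, and
$$Eg(x,t)=\sum a_\xi\, e(x\cdot\xi+t|\xi|^2)\,E\widehat\chi(x+2t\xi,t).$$
For $x$ in a bounded fundamental domain and $t\in I$, Taylor expansion of $E\widehat\chi$ in its time variable shows that the last factor is $1+O(V^{-d})$. Hence $|Eg-\mathcal Ea|\lesssim V^{-d/2}$ there. Apply (3.1) at height $\lambda/2$. ∎

### 3.2. Data on few cubes

Put $\kappa=1/(100(d+2))$. In the next lemma the cubes may be arbitrarily far apart.

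**Lemma 3.2.** *Let $1\le J\le T^{-\kappa}$. Suppose that $a$ is supported on at most $2J$ cubes $Q$ of a grid of side $L$, and that $\|a1_Q\|_2^2\le1/J$ for each of them. If $L^{d/2}/J\lesssim\lambda\le L^{d/2}$, then $D(a,\lambda)\lesssim J^{-c_1}$.*

*Proof.* Since $D(a,\lambda)\le L^{d+2}T$, we may assume that $L^{d+2}T>1/J$. Then $L\ge T^{-1/(2d+4)}$, so $J^{15}/L$ is at most a positive power of $T$. Put
$$V=100dJ^9L,\qquad I_n=[0,T]\cap[n/V,(n+1)/V).$$

*Step 1: distributing the mass among the intervals $I_n$.* Let $0\le\chi_Q\le1$ be a bump function adapted to $3Q$ and equal to $1$ on $Q$. For $|t|\ge L^{-2}$, stationary phase gives
$$|E(\chi_Q^2)(x,t)|\lesssim|t|^{-d/2}\Big(1+\frac{|x+2t\xi_Q|}{L|t|}\Big)^{-d-1}.$$
By Poisson summation, for $1/V\le|t|\le T$,
$$|\mathcal E(\chi_Q^2)(x,t)|\lesssim|t|^{-d/2}(1+L|t|)^d\lesssim V^{d/2}+L^dT^{d/2}=:k^2 .$$

For $g\in L^1(M\times[0,T])$, put $\mathcal Rg=\chi_Q\mathcal E^*g$ and $g_n=g1_{M\times I_n}$. Expand $\|\sum_n\mathcal Rg_n\|_2^2$ and use the kernel bound for nonadjacent intervals. This yields
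$$|\langle g,\mathcal E(a1_Q)\rangle|\lesssim\|a1_Q\|_2\Big[\Big(\sum_n\|\mathcal Rg_n\|_2^2\Big)^{1/2}+k\|g\|_1\Big].$$
Apply the Hahn–Banach theorem on the subspace $\{((\mathcal Rg_n)_n,g)\}$ of $\ell^2(\ell^2)\oplus L^1$. We obtain sequences $a_{Q,n}$, supported in $3Q$, such that
$$\sum_n\|a_{Q,n}\|_2^2\lesssim\|a1_Q\|_2^2,\qquad |\mathcal E(a1_Q)-\mathcal Ea_{Q,n}|\lesssim k\|a1_Q\|_2\ \text{ on }M\times I_n. \tag{3.2}$$
The errors sum over $Q$ to $O(kJ^{1/2})$. This is at most $\lambda/4$ for small $T$, because
$$k^2J/\lambda^2\lesssim(J^{15}/L)^{d/2}+J^3T^{d/2}.$$

*Step 2: one interval.* At a point of $M\times I_n$ where $|\mathcal Ea|>\lambda$, call $Q$ *active* if $|\mathcal Ea_{Q,n}|>\lambda/(8J)$. The inactive cubes contribute at most $\lambda/4$.

Suppose first that all active cubes are within distance $V$ of each other. Then $|\sum_{Q\subset5P}\mathcal Ea_{Q,n}|>\lambda/2$ for some cube $P$ of a fixed grid of side $V$. The coefficients of this sum have $\mu(\cdot,\lambda)\lesssim1/J$. Apply Lemma 3.1, and sum over $P$ and $n$ using (3.2). These points contribute $O(J^{-c_1})$ to $D(a,\lambda)$.

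Otherwise there are active cubes $Q,Q'$ at distance at least $V$. For such cubes,
$$\|\mathcal Ea_{Q,n}\,\mathcal Ea_{Q',n}\|_{L^2(M\times I_n)}^2\lesssim\frac{L^{d-1}}V\|a_{Q,n}\|_2^2\|a_{Q',n}\|_2^2. \tag{3.3}$$
Indeed, insert a time cutoff adapted to $I_n$ with spectrum in $[-V,V]$. Fix $\eta=\xi+\xi'$, and confine
$$|\xi|^2+|\xi'|^2=\tfrac12|\eta|^2+2|\xi-\eta/2|^2$$
to an interval of length $O(V)$. Since $|\xi-\eta/2|\gtrsim V$, the point $\xi$ lies in a spherical shell of thickness $O(1)$. That shell contains $O(L^{d-1})$ lattice points of $3Q$. Plancherel and Cauchy–Schwarz give (3.3).

By (3.2), (3.3) and Chebyshev's inequality, these points contribute
$$\lesssim\lambda^p(J/\lambda)^4L^{d-1}/V\lesssim J^8L/V\le1/J.\qquad∎$$

### 3.3. The induction

Let $\Phi(N)$ be the supremum of $D(a,\lambda)$ over all $\lambda>0$ and all $a$ supported in a cube of side $N$ such that
$$\|a\|_2\le1,\qquad\mu(a,\lambda)\le2^dT^\kappa .$$
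Put $c_2=c_1/2$. For *every* $a$ supported in a cube of side $N$ with $\|a\|_2\le1$, we have
$$D(a,\lambda)\lesssim\mu(a,\lambda)^{c_2}+\Phi(N). \tag{3.4}$$

To see this, use a grid of side $\lambda^{2/d}$. For dyadic $1\le J\le T^{-\kappa}$, let $a_J$ be the restriction of $a$ to the cubes with $\|a1_Q\|_2^2\in(1/(2J),1/J]$. It vanishes unless $2J>1/\mu(a,\lambda)$. Apply Lemma 3.2 to $a_J$ at height $c\lambda J^{-c_2/p}$, with $c$ so small that these heights sum to at most $\lambda/2$. The contribution of $a_J$ is $O(J^{-c_2})$. The rest of $a$, at height $\lambda/2$, contributes $O(\Phi(N))$. This proves (3.4).

**Proposition 3.3.** *There is $c_3\in(0,1]$ such that $\Phi(N)\lesssim_\varepsilon N^\varepsilon T^{c_3}$.*

*Proof.* For $N\le1/T$, use Lemma 3.1 with $V=1/T$ when $\lambda\ge1$, and the bound $D(a,\lambda)\le T$ when $\lambda<1$.

Let $N>1/T$, and choose a dyadic $r\sim T^{-\kappa/(8d+4)}$. We claim that, for sufficiently small $c_3$,
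$$\Phi(N)\lesssim_\varepsilon N^\varepsilon\big(\Phi(N/r)+T^{c_3}\big). \tag{3.5}$$
Take $a$ and $\lambda$ as in the definition of $\Phi(N)$. Write $a=\sum a_\tau$, using $r^d$ cubes of side $N/r$. The pieces with $\|a_\tau\|_2\le r^{-d}$ have total norm at most $r^{-d/2}$, so (1.1) disposes of them.

For the other pieces, put $F_\tau=\eta(t/T)\mathcal Ea_\tau$. Here $\eta$ is a Schwartz function with compact spectrum and $|\eta|\ge1$ on $[0,1]$. Since $N/r\ge T^{-1/2}$, this family is admissible at scale $r$ after parabolic rescaling. The estimates (2.1) and (2.3) hold on $M\times\mathbb R$. For (2.1), multiply by a band-limited spatial cutoff and let its width tend to infinity.

On $nT+[0,T]$ we have $|\eta(t/T)|\lesssim\langle n\rangle^{-1}$. For $\lambda'\le r\lambda$,
$$\mu\Big(\frac{a_\tau}{\|a_\tau\|_2},\frac{\langle n\rangle\lambda'}{\|a_\tau\|_2}\Big)\lesssim\langle n\rangle^2r^{4d+2}T^\kappa\lesssim\langle n\rangle^2T^{\kappa/2}.$$
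Apply (3.4) on each of these intervals and sum over $n$. Since $p-2c_2>1$, we obtain
$$(\lambda')^p|\{|F_\tau|>\lambda'\}|\lesssim\big(T^{c_2\kappa/2}+\Phi(N/r)\big)\|a_\tau\|_2^p\qquad(\lambda'\le r\lambda). \tag{3.6}$$

Split the family at heights $c\lambda r^{-d}$ and $r\lambda$.

- The low part is at most $\lambda/8$ if $c$ is small.
- By (3.6) and (2.1), the $p$th power of the $L^p$ norm of the middle part is $\lesssim N^\varepsilon(T^{c_2\kappa/2}+\Phi(N/r))$.
- By (2.3) and (1.1), the squared $L^2$ norm of the high part is $\lesssim(r\lambda)^{2-p}\sum\|F_\tau\|_p^p\lesssim N^\varepsilon(r\lambda)^{2-p}$.

Chebyshev's inequality gives (3.5).

Now fix $\varepsilon_0>0$. If $T\ge N^{-\varepsilon_0}$, then (1.1) gives $\Phi(N)\lesssim N^{2\varepsilon_0}T^{c_3}$. Otherwise, $O(1/\varepsilon_0)$ applications of (3.5), with $\varepsilon\ll\varepsilon_0^2$, reach the range $N\le1/T$ and give the same bound. ∎

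### 3.4. Summing over heights

Order the coefficients by decreasing modulus, $a_1^*\ge a_2^*\ge\cdots$. Let $a^j$ consist of those with rank in $[2^j,2^{j+1})$. There are $O(\log N)$ nonzero blocks. Put
$$y_j=2^{j/2}a^*_{2^j},\qquad u_j=\mathcal Ea^j/y_j .$$
Then $\sum y_j^2\lesssim\|a\|_2^2$ and $|u_j|\le2^{j/2}$. The coefficients of $u_j$ have $\ell^2$ norm at most $1$ and modulus at most $2^{-j/2}$. Hence (3.4) gives, on $M\times[0,T]$,
$$\lambda^p|\{|u_j|>\lambda\}|\lesssim(2^{-j}\lambda^2)^{c_2}+\Phi(N)\qquad(\lambda\ge1).$$

Let $v_j$ be the restriction of $u_j$ to the set where $|u_j|>\max(1,2^{j/2}\Phi(N)^{1/(2c_2)})$. With $s=p-c_2$, integration in $\lambda$ gives
$$\|u_j-v_j\|_p^p\lesssim T+\Phi(N)\log N,\qquad\|v_j\|_s\lesssim2^{\frac j2(1-\frac ps)},\qquad\|v_j\|_\infty\le2^{j/2}.$$
We have $(L^s,L^\infty)_{1-s/p,\,2}=L^{p,2}\subset L^p$. The $J$-method of real interpolation therefore gives $\|\sum y_jv_j\|_p\lesssim(\sum y_j^2)^{1/2}$. Proposition 3.3 and the triangle inequality bound $\sum y_j(u_j-v_j)$. This proves Theorem A with $c=c_3/p$. ∎

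## 4. Proof of Theorem B

Now $d\ge2$, so $p\le4$. We may assume $2<q<p$. Constants may depend on $d,q,b$. We write $z=(x,t)$, and $r$ is always dyadic.

### 4.1. Weights and refined decoupling

Fix a Schwartz function $\psi$ on $\mathbb R^{d+1}$ with spectrum in a small ball, $\|\psi\|_2=1$, and $|\psi|\gtrsim1$ on $B(0,d+1)$. Put $\phi=|\psi|^2$ and $W(z)=(1+|z|)^{-10d}$. For a kernel $\chi$ and $\tau\in\mathcal D_r$, write
$$\chi_\rho(z)=\rho^{-d-1}\chi(z/\rho),\qquad\chi_{\tau,\rho}(x,t)=\frac1{r\rho^{d+1}}\,\chi\Big(\frac{x+2t\xi_\tau}\rho,\frac t{r\rho}\Big).$$
Thus $\chi_{\tau,\rho}$ is adapted to a tube of width $\rho$ and length $r\rho$.

If $g\ge0$, translation by a vector in the $k$-fold dilate of this tube changes $g*W_{\tau,\rho}$ by a factor $O((1+k)^{10d})$. In particular, $g*W_{\tau,\rho}$ is *essentially constant* on cubes of side $\rho$, meaning that its values on such a cube are comparable.

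The next lemma is a form of the refined decoupling theorem of [GIOW]. We include its proof.

**Lemma 4.1.** *Let $(f_\tau)_{\tau\in\mathcal D_r}$ be admissible. Put $f=\sum f_\tau$ and $w=\sum|f_\tau|^2*W_{\tau,r}$. Then*
$$\int|f|^pw^{-2/d}\lesssim_\varepsilon r^\varepsilon\sum\|f_\tau\|_2^2 .$$

*Proof.* For $\sigma\in\mathcal D_\rho$ with $\rho\le r$, define $f_\sigma$ and $w_\sigma$ by summing over $\tau\subset\sigma$. Put $I(\sigma)=\int|f_\sigma|^pw_\sigma^{-2/d}$, omitting terms that vanish identically.

Fix a large dyadic $k$, and suppose $k^2\rho\le r$. Tile space by boxes $\Box$ with centers $z_\Box$, having sides $k^2\rho$ in the variables $x+2t\xi_\sigma$ and $k^2\rho^2$ in $t$. Let $\psi_\Box$ be the copy of $\psi$ adapted to $\Box$. Let $\sigma'$ range over the cubes of $\mathcal D_{k\rho}$ inside $\sigma$. The rescaled form of (2.1) and Hölder's inequality give
$$\int_\Box|f_\sigma|^p\lesssim_\varepsilon k^\varepsilon\Big(\sum_{\sigma'}\|\psi_\Box f_{\sigma'}\|_p^2\Big)^{p/2}\le k^\varepsilon w_\sigma(z_\Box)^{2/d}\sum_{\sigma'}\frac{\|\psi_\Box f_{\sigma'}\|_p^p}{w_{\sigma'}(z_\Box)^{2/d}}.$$

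For each $\tau\subset\sigma$, the box $\Box-z_\Box$ lies in a bounded dilate of the tube of $W_{\tau,r}$. The weights are therefore essentially constant on $\Box$ and vary polynomially away from it, uniformly in $k$. Summing over $\Box$ gives
$$I(\sigma)\le C_\varepsilon k^\varepsilon\sum_{\sigma'}I(\sigma').$$

If instead $k^2\rho>r$, then $|f_\sigma|^2\lesssim_kw_\sigma$, so $I(\sigma)\lesssim_k\sum_{\tau\subset\sigma}\|f_\tau\|_2^2$. Choose $k$ with $C_\varepsilon\le k^\varepsilon$ and iterate. ∎

### 4.2. Setup

Fix $R_*$. Let $K<\infty$ be the least constant such that $\|F\|_{p,\infty}^p\le K[F]_{q,p}^p$ for all admissible families at scales $R\le R_*$. We must bound $K$ independently of $R_*$.

Fix such a family with $[F]_{q,p}=1$, and fix $\lambda>0$. For $\tau\in\mathcal D_r$ with $r\le R$, put
$$F_\tau=\sum_{\theta\subset\tau}F_\theta,\qquad m_\tau=(R/r)^{d(1-2/q)}\Big(\sum_{\theta\subset\tau}\|F_\theta\|_p^q\Big)^{2/q}.$$
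Given $H\ge1$, call $\tau$ *heavy* if $m_\tau>Hr^{-d}$, and *light* otherwise. Parabolic rescaling and the identity $\sum m_\tau^{q/2}=r^{-d(q/2-1)}$ give
$$\|F_\tau\|_{p,\infty}^p\le Km_\tau^{p/2},\qquad\sum_\tau m_\tau\le1,\qquad\sum_{\tau\text{ heavy}}m_\tau\le H^{1-q/2}. \tag{4.1}$$
The decay in the last inequality is our only use of $q>2$.

Let $S=\sum_\theta|F_\theta|^2$, and let $S^*$ be its Hardy–Littlewood maximal function. Then $\|S^*\|_{p/2}\lesssim1$. Let $S_r(z)$ be the infimum of $S^*$ over the dyadic cube of side $r^2$ containing $z$. The function $S_r$ is constant on these cubes and nonincreasing in $r$. It satisfies
$$S*\big[\rho^{-d-1}(1+|\cdot|/\rho)^{-d-2}\big]\lesssim S_r\qquad(\rho\ge r^2). \tag{4.2}$$

For $r^2\le R$ and $r\le\rho\le r^2$, put
$$h_{\tau,\rho}=|F_\tau|^2*W_{\tau,\rho},\qquad\Gamma_r=\sum_{\tau\in\mathcal D_r}h_{\tau,r^2}.$$
Since $|\xi|^2-|\xi'|^2=(\xi-\xi')\cdot(\xi+\xi')$, every point $(\eta,\omega)$ in the spectrum of $|F_\tau|^2$ satisfies
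$$|\omega-2\xi_\tau\cdot\eta|\lesssim|\eta|/r+R^{-2}. \tag{4.3}$$
Hence $|F_\tau|^2*\phi_\rho$ has spectrum in the box
$$|\eta|\lesssim1/\rho,\qquad|\omega-2\xi_\tau\cdot\eta|\lesssim1/(r\rho).$$
It is therefore unchanged by convolution with $\chi_{\tau,\rho}$, for a suitable fixed Schwartz function $\chi$. We also have $\phi_\rho*|\chi_{\tau,\rho}|\lesssim W_{\tau,\rho}$, and $W_{\tau,\rho}*W_{\tau,\rho'}\lesssim W_{\tau,\rho'}$ for $\rho\le\rho'$. It follows that
$$|F_\tau|^2*\phi_\rho\lesssim h_{\tau,\rho},\qquad h_{\tau,\rho}*\phi_{\rho'}\lesssim h_{\tau,\rho'}\qquad(r\le\rho\le\rho'\le r^2). \tag{4.4}$$

Finally, apply Plancherel to $F\,\psi((z-\cdot)/r^2)$. Together with (4.2) and (4.4), this gives
$$|F|^2*\phi_{r^2}\lesssim\begin{cases}\Gamma_r,&r^2\le R,\\ S_r,&r^2>R.\end{cases} \tag{4.5}$$

### 4.3. Local averages rarely exceed $S_r$

**Lemma 4.2.** *There are constants $C_0,c_0>0$ with the following property. For $r^2\le R$ and $g>0$, the dyadic cubes of side $r^2$ that meet $\{\Gamma_r\ge\max(g,C_0S_r)\}$ have total measure $\lesssim r^{-c_0}Kg^{-p/2}$.*

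*Proof.* Put $\rho=R^{3/2}$, so that $\rho\ge r^3$. Take $\widehat\chi\in C_c^\infty$ equal to $1$ on a large ball, and set
$$h_\tau'=h_{\tau,r^2}-h_{\tau,r^2}*\chi_\rho .$$
The function $(F_\theta\overline{F_{\theta'}})*\chi_\rho$ vanishes unless $|\xi_\theta-\xi_{\theta'}|\lesssim1/R$. Also, $|\chi_\rho|*W_{\tau,r^2}$ is dominated by the kernel in (4.2), uniformly in $\tau$. Hence
$$\Gamma_r=\sum_\tau h'_\tau+O(S_r). \tag{4.6}$$

By (4.3), we have $|\eta|\ge1/\rho\ge rR^{-2}$ on the spectrum of $h_\tau'$. Thus $h_\tau'=\Pi_\tau h_\tau'$, where $\Pi_\tau$ has symbol
$$\varphi\big(r(\omega-2\xi_\tau\cdot\eta)/|\eta|\big)$$
for a fixed $\varphi\in C_c^\infty(\mathbb R)$. These symbols are linear images of one Mikhlin symbol. So the operators $\Pi_\tau$ are uniformly bounded on $L^s$ for $1<s<\infty$.

At a fixed nonzero frequency, the symbol vanishes unless $\xi_\tau$ lies in a slab of width $O(1/r)$. This holds for $O(r^{d-1})$ cubes $\tau$. Give $\mathcal D_r$ its uniform probability measure. The map
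$$(g_\tau)\longmapsto r^{-d}\sum_\tau\Pi_\tau g_\tau$$
then has norm $O(r^{-1/2})$ on $L^2$, and norm $O(1)$ on every $L^s$ with $1<s<\infty$. By interpolation, its norm on $L^{p/2,\infty}$ is $O(r^{-c})$ for some $c>0$.

By (4.1), $\|h_\tau'\|_{p/2,\infty}\lesssim K^{2/p}m_\tau$. Apply the preceding bound to $g_\tau=r^dh_\tau'$ for light $\tau$. For heavy $\tau$, use the triangle inequality in the normable space $L^{p/2,\infty}$. This gives
$$\Big\|\sum h_\tau'\Big\|_{p/2,\infty}\lesssim(Hr^{-c}+H^{1-q/2})K^{2/p}.$$
Take $H=r^{c/2}$.

The function $\Gamma_r$ is essentially constant on cubes of side $r^2$. So if $C_0$ is large, (4.6) shows that $|\sum h'_\tau|\gtrsim g$ throughout each cube in the statement. The lemma follows. ∎

### 4.4. The exceptional set

Put $\delta=c_0/(3p)$. For $r^2\le R$, define
$$X_r=\{|F|>\lambda\}\cap\{\Gamma_r>C_0S_r+\lambda^2r^{-d-\delta}\}.$$

**Proposition 4.3.** *There is $\beta>0$ such that $|X_r|\lesssim r^{-\beta}K\lambda^{-p}$.*

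*Proof.* Since $|X_r|\le K\lambda^{-p}$, we may assume that $r$ is large. We write $\lessapprox$ for an inequality that holds up to a factor $C_\varepsilon r^\varepsilon$, for every $\varepsilon>0$.

*Parameters.* Put $\gamma=\delta(p-p_0)/8$ and $J=\lceil1/\gamma\rceil$. Note that $\gamma<\delta$. For $0\le j\le J$, let
$$\rho_j=r^{1+j/J},\qquad\nu_j=\nu^{3^{j+1}},$$
where $\nu$ is defined by $\nu_J^2=r^{-\gamma}$. Define $H$ by $H^{p/2}=\nu^{-1/d}$. Then $1/\nu$ and $H$ are fixed positive powers of $r$, and $H^{p/2}\le r^\gamma$.

*Reduction to one amplitude.* Split $(F_\tau)_{\tau\in\mathcal D_r}$ at heights $c\lambda r^{-d}$ and $\lambda r$, where $c$ is a small dyadic constant. The low part is at most $\lambda/4$. By (2.3) and (4.1), the high part has squared $L^2$ norm $O(K(\lambda r)^{2-p})$. It therefore exceeds $\lambda/4$ on a set of measure $O(r^{2-p}K\lambda^{-p})$.

The middle part is a sum of $O(\log r)$ functions $\sum_\tau f_\tau$, where
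$$f_\tau=P_\tau\big(F_\tau1_{\{\alpha/2<|F_\tau|\le\alpha\}}\big),\qquad\alpha=B\lambda r^{-d},\qquad B\text{ dyadic}.$$
Fix $B$. By (2.1) and (4.1),
$$\Big\|\sum_{\tau\text{ heavy}}f_\tau\Big\|_p^p\lessapprox KH^{(1-q/2)p/2},$$
which is a power saving. It remains to bound the measure of
$$X=X_r\cap\{|f|>c'\lambda/\log r\},\qquad f=\sum_{\tau\text{ light}}f_\tau .$$

For the rest of this proof, sums are over light $\tau$. Put
$$A=r^d\alpha^2=B^2\lambda^2r^{-d},\qquad\Omega=KH^{p/2}A^{-p/2},\qquad w=\sum|f_\tau|^2*W_{\tau,r}.$$
By (2.3) and (4.1),
$$\|f_\tau\|_\infty\lesssim\alpha,\qquad\alpha^{-p}\|F_\tau\|_{p,\infty}^p\le\Omega,\qquad\sum\|f_\tau\|_2^2\lesssim A\Omega. \tag{4.7}$$
We cover $X$ by three regions.

*Region 1: $w\le\nu A$.* By Lemma 4.1, the integral of $|f|^p$ over this region is
$$\lessapprox(\nu A)^{2/d}A\Omega=\nu^{1/d}K .$$

*Region 2: the points of $X$ where $\Gamma_r\ge r^{-3\delta}A$.* On any cube $Q$ of side $r^2$, multiplying by a copy of $\psi$ and applying (2.1) gives $\int_Q|f|^p\lessapprox A^{p/2}|Q|$. On $X$ we have $\Gamma_r>C_0S_r$, so Lemma 4.2 applies. The integral of $|f|^p$ over this region is therefore
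$$\lessapprox r^{-c_0+3\delta p/2}K=r^{-c_0/2}K .$$

*Region 3: the rest of $X$.* Here $\lambda^2r^{-d-\delta}<\Gamma_r<r^{-3\delta}A$. Thus the region is empty unless $B>r^\delta$. At each of its points,
$$w>\nu A,\qquad\Gamma_r\le\nu_J^2A. \tag{4.8}$$
We count the dyadic cubes of side $r$ that meet this region. Define
$$y_{\tau,j}=\min(1,\alpha^{-2}h_{\tau,\rho_j}),\qquad Z_j=r^{-d}\sum_\tau y_{\tau,j}^2*\phi_{\tau,\rho_j}.$$
By the slow variation of $h_{\tau,\rho_j}$, we have $Z_j\sim r^{-d}\sum y_{\tau,j}^2$, and $Z_j$ is essentially constant on cubes of side $r$. Also, $|f_\tau|^2*W_{\tau,r}\lesssim\alpha^2y_{\tau,0}$. Using $y_{\tau,j}^2\le y_{\tau,j}$, (4.4) and Cauchy–Schwarz, we obtain
$$w/A\lesssim Z_0^{1/2},\qquad Z_j*\phi_{\rho_{j+1}}\lesssim Z_{j+1}^{1/2},\qquad Z_J\lesssim\Gamma_r/A .$$

Since $r$ is large, (4.8) implies $Z_0>\nu_0$ and $Z_J\le\nu_J$. So there is $j<J$ with $Z_j>\nu_j$ and $Z_{j+1}\le\nu_{j+1}=\nu_j^3$. Throughout the cube of side $r$ containing the point, we then have
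$$Z_j-Z_j*\phi_{\rho_{j+1}}\gtrsim\nu_j\ge\nu_J. \tag{4.9}$$

The $\tau$th summand of $Z_j$ has spectrum in the box
$$|\eta|\lesssim1/\rho_j,\qquad|\omega-2\xi_\tau\cdot\eta|\lesssim1/(r\rho_j).$$
A frequency $\zeta=(\eta,\omega)$ lies in $O(r^{d-1}/(\rho_j|\zeta|))$ of these boxes. This is trivial when $|\zeta|\lesssim1/(r\rho_j)$. Otherwise, membership forces $|\eta|\sim|\zeta|$ and confines $\xi_\tau$ to a slab of width $O(1/(r\rho_j|\zeta|))$.

We also have $|1-\widehat\phi(\rho_{j+1}\zeta)|^2\lesssim\rho_{j+1}|\zeta|$. Since $4>p/2$, (4.7) gives $\int y_{\tau,j}^4\lesssim\Omega$. By Plancherel,
$$\|Z_j-Z_j*\phi_{\rho_{j+1}}\|_2^2\lesssim r^{-2d}\,r^{d-1}\frac{\rho_{j+1}}{\rho_j}\,r^d\Omega\le r^{\gamma-1}\Omega .$$
Together with (4.9), this bounds the number of cubes by a constant times
$$r^{-d-1}\nu_J^{-2}r^{\gamma-1}\Omega\le r^{3\gamma}K(B\lambda)^{-p}. \tag{4.10}$$

On each such cube, multiply $f$ by a copy of $\psi$ adapted to the cube. The Fourier transform of the product is supported within $O(1/r)$ of the paraboloid. It is bounded by $O(\alpha r^{d+1})$, because the spectra of the summands have bounded overlap. Slice this neighborhood into translates of the paraboloid and apply the linear estimate in (2.2). The $L^{p_0}$ norm of $f$ on the cube is then $O(\alpha r^d)=O(B\lambda)$.

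Each cube thus meets $X$ in measure $\lessapprox B^{p_0}$. By (4.10) and $B>r^\delta$, Region 3 has measure
$$\lessapprox r^{3\gamma}B^{p_0-p}K\lambda^{-p}\le r^{-5\gamma}K\lambda^{-p}.$$
Chebyshev's inequality gives a power saving in Regions 1 and 2 as well. Summing over $B$ completes the proof. ∎

### 4.5. The remaining set

Let $r_0$ be a large dyadic constant, and put
$$U=\{|F|>\lambda\}\setminus\bigcup_{r_0\le r\le R^{1/2}}X_r .$$
We will prove that
$$|U|\le C(r_0)\lambda^{-p}. \tag{4.11}$$
Proposition 4.3 then gives $K\le C(r_0)+Cr_0^{-\beta}K$, and Theorem B follows by taking $r_0$ large. If $R<r_0$, then (4.11) follows from the triangle inequality. So assume $R\ge r_0$.

Put $\vartheta_r=r^dS_r/\lambda^2$. By (4.5) and the definition of $U$,
$$|F|^2*\phi_{r^2}\lesssim\lambda^2r^{-d}(\vartheta_r+r^{-\delta})\quad\text{on }U,\qquad r_0\le r\le R. \tag{4.12}$$
For a small constant $\vartheta\in(0,1)$, define the decreasing sets
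$$U_r=\Big\{z\in U:\sum_{r_0\le s\le r}\vartheta_s(z)\le\vartheta\Big\}.$$
In this subsection, $s$ denotes a dyadic scale.

*Step 1: $U_r$ is sparse.* For a bounded measurable set $Y$, put
$$\Sigma(Y)=\sup_{z\in Y}\int_Y(1+|z-z'|)^{-d/2}\,dz'<\infty .$$
The $TT^*$ method, stationary phase and Schur's test give $\|Eg\|_{L^2(Y)}^2\lesssim\Sigma(Y)\|g\|_2^2$ for $g$ supported in a fixed ball.

Let $f$ be the sum of an admissible family at scale $R$, and let $s\le R$. The spectrum of $f\,\psi((z-\cdot)/s^2)$ lies within $O(s^{-2})$ of the paraboloid. Slicing and Cauchy–Schwarz give, for every $z$,
$$\int_{Y\cap B(z,(d+1)s^2)}|f|^2\lesssim\Sigma(Y)\,s^{2d}\,(|f|^2*\phi_{s^2})(z). \tag{4.13}$$

Take $Y=U_r\cap Q$, where $Q$ is a dyadic cube of side $r^2$. For $z\in Y$ and $r_0\le s\le r$, (4.12) and (4.13) give
$$|Y\cap B(z,(d+1)s^2)|\lesssim\Sigma(Y)\,s^d\,(\vartheta_s(z)+s^{-\delta}).$$
At distance $\sim s^2$, the kernel defining $\Sigma$ has size $s^{-d}$. Summing over $s$ yields
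$$\Sigma(Y)\le Cr_0^{2d+2}+C(\vartheta+r_0^{-\delta})\Sigma(Y),$$
with $C$ independent of $\vartheta$ and $r_0$. Fix $\vartheta$ small and take $r_0$ large, so that the last term can be absorbed. From now on, constants may depend on $r_0$. We have shown that
$$\Sigma(U_r\cap Q)\lesssim1,\qquad\frac{|U_r\cap Q|}{|Q|}\lesssim r^{-d-2}\big(\vartheta_r|_Q+r^{-\delta}\big). \tag{4.14}$$

*Step 2: the first and last sets.* On $U\setminus U_{r_0}$ we have $S^*\gtrsim\lambda^2$. This set therefore has measure $O(\lambda^{-p})$.

To bound $U_R$, split each $F_\theta$ at height $c\lambda R^{-d/2}\|F_\theta\|_p$. Since $\sum\|F_\theta\|_p^2\le1$, the low part is at most $\lambda/2$ for small $c$. The high part $f$ satisfies
$$\|f\|_2^2\lesssim(\lambda R^{-d/2})^{2-p}=\lambda^{2-p}R^2 .$$
Apply (4.13) with $s=R$ and $Y=U_R\cap Q$. Average over $z\in Q$ and sum over $Q$. By (4.14),
$$\lambda^2|U_R|\lesssim R^{-2}\|f\|_2^2\lesssim\lambda^{2-p}.$$

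*Step 3: the intermediate sets.* Put $\vartheta'=\vartheta/(8(1+2^d))$. We may assume that $\sum_{s\ge r_0}s^{-\delta}\le\vartheta'$. Call a scale $s$ *marked at $z$* if $s^{-\delta}\le\vartheta_s(z)\le1$ and at least one of the following holds:
$$\text{(i) }\ S_{2s}(z)<\tfrac12S_s(z),\qquad\qquad\text{(ii) }\ \vartheta_s(z)\ge\vartheta' .$$
Whether $s$ is marked depends only on the dyadic cube of side $s^2$ containing $z$.

Let $z\in U_r\setminus U_{2r}$, where $r_0\le r<R$. Since $\vartheta_{2r}\le2^d\vartheta_r$, we have $\sum_{r_0\le s\le r}\vartheta_s(z)\ge8\vartheta'$. We bound the contribution of unmarked scales to this sum.

- If $s<r$ and (i) fails, then $\vartheta_s\le2^{1-d}\vartheta_{2s}\le\frac12\vartheta_{2s}$. These scales contribute at most half of the sum.
- The scales with $\vartheta_s<s^{-\delta}$ contribute at most $\vartheta'$.
- The scale $s=r$ contributes at most $\vartheta'$ if (ii) fails.

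The marked scales therefore contribute at least $2\vartheta'$. Moreover, $z\in U_s$ for every $s\le r$. Integrating and using (4.14), we obtain
$$|U_{r_0}\setminus U_R|\lesssim\sum_s\int_{U_s}\vartheta_s1_{\{s\text{ marked}\}}\lesssim\int\sum_{s\text{ marked}}s^{-d-2}\vartheta_s^2 .$$

At a marked scale, $p\le4$ gives
$$s^{-d-2}\vartheta_s^2\le s^{-d-2}\vartheta_s^{p/2}=(S_s/\lambda^2)^{p/2}.$$
Along the scales of type (i), the values $S_s$ decrease geometrically. Their contribution is thus $O((S^*/\lambda^2)^{p/2})$. At scales of type (ii) we have $s^{-d}\lesssim S^*/\lambda^2$, and summing $s^{-d-2}$ gives the same bound. Hence
$$|U_{r_0}\setminus U_R|\lesssim\lambda^{-p}\int(S^*)^{p/2}\lesssim\lambda^{-p}.$$
This proves (4.11), and with it Theorem B. ∎

## 5. Proofs of Theorem C and Corollary D

For the upper bounds with $q>2$, we may assume $q<p$.

**The case $s=p$.** For each dyadic $\lambda$, split the family at heights $c\lambda R^{-d}$ and $\lambda$. The low part is at most $\lambda/2$. By (2.3), the high parts contribute to $\sum_\lambda\lambda^p|\{|F|>\lambda\}|$ at most a constant times
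$$\sum_\lambda\lambda^{p-2}\sum_\theta\int_{|F_\theta|>\lambda}|F_\theta|^2\lesssim\sum_\theta\|F_\theta\|_p^p\le[F]_{q,p}^p .$$
Let $n_{\theta,\lambda}$ be the $L^p$ norm of the middle piece of $F_\theta$. Then $\sum_\lambda n_{\theta,\lambda}^p\lesssim(\log R)\|F_\theta\|_p^p$. By Theorem B and Minkowski's inequality, the middle parts contribute at most a constant times
$$R^{dp(\frac12-\frac1q)}\sum_\lambda\Big(\sum_\theta n_{\theta,\lambda}^q\Big)^{p/q}\lesssim(\log R)\,[F]_{q,p}^p .$$

**The case $s\ne p$.** Put $n_\theta=\|F_\theta\|_s$, and normalize so that $\sum n_\theta^q=1$. Give each $\theta$ the mass $n_\theta^q+R^{-d}$, so that $\mathcal D_R$ has total mass $2$. For functions on $\mathcal D_R\times\mathbb R^{d+1}$, define
$$\mathcal Th=R^{-d(\frac12-\frac1q)}\sum_\theta n_\theta P_\theta h_\theta .$$
This operator has three bounds.

- Its $L^2\to L^2$ norm is $O(1)$, because $R^{-d(1-2/q)}n_\theta^2\le n_\theta^q+R^{-d}$.
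- Its $L^p\to L^{p,\infty}$ norm is $O(1)$, by Theorem B and Jensen's inequality.
- Its $L^\infty\to L^\infty$ norm is $O(R^{d/2})$, by Hölder's inequality.

Apply the Marcinkiewicz interpolation theorem, and take $h_\theta=F_\theta/n_\theta$.

**The case $q=2$, $s>p$.** Choose $q_1>2$ so close to $2$ that $s_1=sq_1'/2>p$. By the previous case, the map $h\mapsto\sum P_\theta h_\theta$ has norm $O(R^{d/q_1'-(d+2)/s_1})$ from $\ell^{q_1}(L^{s_1})$ to $L^{s_1}$. It has norm $O(1)$ from $\ell^1(L^\infty)$ to $L^\infty$. Complex interpolation, with weight $q_1'/2$ on the first estimate, gives the norm $O(R^{d/2-(d+2)/s})$ from $\ell^2(L^s)$ to $L^s$.

**Corollary D.** After a Galilean transformation, $a$ is supported in $[0,R)^d$ for a large dyadic $R\sim N$. Apply the upper bounds to the admissible family
$$F_\theta(x,t)=\psi(x/R^2,t/R^2)\,\mathcal E(a1_{R\theta})(x/R,t/R^2).$$
Each cube $R\theta$ contains $O(1)$ lattice points, so $\|F_\theta\|_s\lesssim R^{2(d+1)/s}\|a1_{R\theta}\|_q$. By periodicity in $x$, we have $\|F\|_s\gtrsim R^{2(d+1)/s}\|\mathcal Ea\|_{L^s(M\times[0,1])}$. The corollary follows.

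**Sharpness.** We use the classical example from [B]. By the preceding transference, it suffices to show that $\|\mathcal Ea\|_s\gtrsim\Delta_s(N)N^{d/2}$ for large $N$, where $\Lambda=\mathbb Z^d$ and $a=1_{[0,N)^d}$.

For $s<p$, use the $L^2$ norm. For $s>p$, integrate over $|x|\le c/N$, $0\le t\le c/N^2$.

For $s=p$, let $k\le N^{1/2}$ be odd, let $j$ be a reduced residue modulo $k$, and let $m\in(\mathbb Z/k\mathbb Z)^d$. Consider the box
$$|x-m/k|\le c/N,\qquad|t-j/k|\le c/N^2 .$$
On this box, split each one-dimensional factor of $\mathcal Ea$ into residue classes modulo $k$. Up to an error $O(k)$, the factor equals a normalized Gauss sum of modulus $k^{-1/2}$ times an integral of modulus $\sim N$. Hence $|\mathcal Ea|\gtrsim N^dk^{-d/2}$ on the box.

These boxes are disjoint. Writing $\varphi$ for Euler's function, we get
$$\|\mathcal Ea\|_p^p\gtrsim N^{d+2}\sum_{\substack{k\le N^{1/2}\\k\text{ odd}}}\frac{\varphi(k)}{k^2}\gtrsim N^{dp/2}\log N.\qquad∎$$
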